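# Randomized Consensus against an Oblivious Adversary Takes Θ(log log n) Steps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that randomized binary consensus among $n$ processes with read-write registers and private coins requires $\Omega(\log\log n)$ expected steps by some process, even against an *oblivious* adversary. This matches Aspnes's upper bound from 2012. To our knowledge, no super-constant lower bound was known. The result allows unboundedly many multi-writer registers of unbounded size, and it also covers protocols that agree only with constant probability. The proof uses a device resembling *abstract presampling tapes* from the verification of concurrent probabilistic programs. We re-encode a random schedule as a family of independent tapes, show that the logarithm of the frequency of each decision is close to a Lipschitz function of these tapes, and deduce that a fast protocol must produce both decisions in one execution.

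## 1 Introduction

Consensus is a basic synchronization task: each process proposes a bit, and all must decide on the same proposed bit. Asynchronous processes that share only registers cannot solve it deterministically in a wait-free manner [FLP85, LA87]. Randomization makes it solvable, at a cost that depends on what the scheduler can observe.

Against a scheduler that sees all past coin flips, the optimal total number of steps is $\Theta(n^2)$ [AC08]. An *oblivious* adversary instead fixes the schedule in advance. For this adversary, Aspnes [Asp15] gave a protocol in which each process takes $O(\log\log n)$ expected steps.

It has remained open whether this is optimal, and even whether a constant number of steps suffices [Asp20]. Nearby problems suggest room for improvement. Consensus takes $O(\log^* n)$ steps with unit-cost snapshots [Asp15] or max registers [AEr19], and test-and-set takes $O(\log^* n)$ steps with ordinary registers [GW19]. The known general lower bound [ACH10] gives only an exponentially small probability of running for long, which is compatible with constant expected cost.

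In this paper, we show that $\Theta(\log\log n)$ is the correct answer.

Our method resembles an idea behind the Coneris logic of Li et al. [LAG+25]. A concurrent module may consume randomness irregularly and still be described by an *abstract tape*, a re-encoding of that randomness which can be sampled in advance. For example, one tape per key makes the analysis of a concurrent hash function independent of the interleaving. We re-encode the randomness of the *adversary*, with one tape for each view that a writer might have. Our proofs are not mechanized.

**Contributions.** We establish the following:

- A tight $\Omega(\log\log n)$ lower bound for binary consensus against an oblivious adversary. A process named in advance takes this many steps with probability $1-o(1)$.
- The same bound for *conciliators*, which need to agree only with constant probability.
- As consequences, separations of register-based consensus from test-and-set, and from consensus with snapshots or max registers.
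- A representation of a randomly overwritten register by independent tapes, accurate up to a polylogarithmic factor for all values at once, however rare.

**Outline.** Section 2 explains the obstacles informally, and Section 3 fixes the model. Section 4 states the theorem and defines the adversary, together with an idealized description of its executions. Section 5 constructs the tapes for one register, and Section 6 composes them to prove the theorem. Section 7 proves that the idealization is sound. Sections 8 and 9 discuss related work and open questions.

## 2 Motivation and Technical Challenges

This section gives intuition only.

**Flushing a Register.** Suppose each process writes its input to a register, reads the register, and returns what it sees. In lockstep, everyone agrees. The adversary can prevent this by holding back many processes and releasing their writes between the reads. We call these processes *flushers*.

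An oblivious adversary does not know where a flusher will write, so it covers only registers that are written with sufficient probability. A protocol can keep registers at every scale of probability. Some register may then be written exactly once, and all its later readers learn a common value. Even if these readers are few, they can relay the value through a register that nobody else writes. We therefore cannot discard rare views as small errors.

**Multiplicative Reasoning with Tapes.** Let $\mu(B)$ be the fraction of processes whose final view lies in a set $B$. This fraction is random. We design the schedule so that $\ln\mu(B)$ fluctuates by only about $5^T$ after $T$ steps, for each fixed $B$.

If both decisions are reasonably likely on average, neither can then be extremely rare in a typical execution. Our adversary lets $n^{\Theta(40^{-T})}$ processes take $T$ steps. When $T$ is a small multiple of $\log\log n$, this is enough for both decisions to appear.

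Concentration would follow if $\ln\mu(B)$ were Lipschitz in the logarithms of the write times. It is not: when two writes nearly coincide, a tiny perturbation changes which one survives. Abstract tapes remove this difficulty. We re-encode the same randomness so that the visibility of each value is, approximately, a well-behaved function of its own tape.

**Stale Values.** Flushers cannot overwrite a register that is private to another process. A reader can also learn about such a register indirectly, from writes that failed to appear. Our idealization models these *stale* reads by a lottery. The weights of the lottery vary smoothly, yet with high probability it reproduces every read of the actual execution.

## 3 Preliminaries

We write $\log$ for the binary logarithm and $\ln$ for the natural one. Throughout, $n$ is sufficiently large. The symbols $C,c$ denote positive absolute constants that may change between occurrences. No constant depends on the protocol.

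### 3.1 Probability Theory

We use Chernoff bounds and the marking and strong Markov properties of Poisson processes [LP17]. We also use two further standard facts.

- **Mecke equation** [LP17, Theorem 4.4]. For a Poisson process $\mathcal A$ with $\sigma$-finite intensity $\rho$ and a measurable $h\ge0$,
$$\mathbb E\sum_{p_1,\dots,p_k\in\mathcal A\text{ distinct}}h(\vec p,\mathcal A)=\int\mathbb E\,h(\vec p,\mathcal A\cup\{p_1,\dots,p_k\})\,d\rho^k(\vec p).$$
- **Efron–Stein inequality** [BLM13, Theorem 3.1]. For a square-integrable function $F$ of finitely many independent variables, $\operatorname{Var}F\le\sum_i\mathbb E\operatorname{Var}_iF$. Here $\operatorname{Var}_i$ is the variance over the $i$-th variable alone.

The following is an instance of a known concentration phenomenon (see [BH97]). We include a proof.

**Lemma 3.1.** *Let $\xi_1,\xi_2,\dots$ be logarithms of independent exponential variables of mean $1$. If $F$ is bounded and measurable and $|F(\xi)-F(\xi')|\le K\sup_i|\xi_i-\xi_i'|$, then $\operatorname{Var}F\le9K^2$.*

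*Proof.* With $x=e^u$, the density of $\xi_i$ at $u$ is $xe^{-x}$, which is at least $\ln2\cdot\min(e^{-x},1-e^{-x})$. Let $f$ be bounded and Lipschitz, and vanish at the median. Integration by parts gives $\mathbb Ef^2\le(2/\ln2)\,\mathbb E|ff'|$. By Cauchy–Schwarz, $\operatorname{Var}f\le9\,\mathbb Ef'^2$.

The function $F_k=\mathbb E[F\mid\xi_1,\dots,\xi_k]$ satisfies the same Lipschitz condition as $F$, so $\sum_i|\partial_iF_k|\le K$ almost everywhere. Efron–Stein gives $\operatorname{Var}F_k\le9K^2$. Finally, $F_k\to F$ in $L^2$. ∎

### 3.2 Protocols and Schedules

Processes $1,\dots,n$ share atomic multi-writer registers with fixed initial values. They know $n$ and their identities. A *step* is one read or write, followed by local computation. Each process has an input bit and may irrevocably *decide* a bit, after which its steps do nothing.

The coins of process $i$ are presampled on a *coin tape* $\kappa_i$, and these tapes are independent. Given $\kappa=(\kappa_1,\dots,\kappa_n)$, the protocol is deterministic. We extend it arbitrarily to sequences of responses that never occur.

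A *schedule* is a sequence of identities chosen independently of $\kappa$. A protocol is *valid* if every decision is the input of some process. An execution has *agreement* if no two processes decide differently.

## 4 The Adversary

### 4.1 Main Theorem

Set
$$T=\left\lfloor\tfrac1{16}\log\log n\right\rfloor,\qquad\eta=(\log n)^{-1/2}.$$

**Theorem 4.1.** *For every valid $n$-process protocol, there are inputs and a finite schedule for which at least one of the following holds.*

*(a) Some fixed process is scheduled $T$ times and, with probability at least $1-\eta$, has not decided.*

*(b) With probability at least $1-\eta$, two processes decide differently.*

**Corollary 4.2.** *Suppose a valid protocol has agreement with probability greater than $\eta$ for all inputs and schedules. Then, for some inputs and schedule, some process takes at least $(1-\eta)T$ steps in expectation. In particular, the expected individual step complexity of binary consensus against an oblivious adversary is $\Theta(\log\log n)$.*

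*Proof.* The hypothesis excludes (b), so (a) holds. The matching upper bound is the protocol of [Asp15], which solves binary consensus in this model in $O(\log\log n)$ expected individual steps. ∎

The lower bound applies to the maximum of the processes' expected costs, and hence also to the expectation of the maximum. It needs no crashes, since the finite schedule can be continued fairly.

### 4.2 The Random Schedule

The schedule consists of *layers* $1,\dots,T$. Each layer has its own time axis $(0,\infty)$. Define
$$N_s=n^{40^{-s}/4}\quad(0\le s\le T),\qquad A=N_T,$$
and, for $0\le j<s\le T$, define rates $M_{j,s}$ by
$$M_{j,j+1}=N_{j+1}^{10},\qquad M_{j,s+1}=M_{j,s}N_s^{20}.$$
Since $200^T\le\sqrt{\log n}$, we have
$$\ln A\ge\tfrac16\,5^T\sqrt{\log n}.\tag{1}$$
In particular, $2^T$ and $1/\eta$ are $A^{o(1)}$. Let $\nu$ be the distribution on $(0,\infty)$ with density $(1+t)^{-2}$. Let $\theta\in[0,1]$ be a parameter, to be chosen in Section 6.3.

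**Agents.** An *agent of rank $j$* takes one *ordinary* step in each of the layers $1,\dots,j$. It carries a *seed* made of the following independent components:

- a uniform identity in $\{1,\dots,n\}$;
- an input that is $1$ with probability $\theta$;
- for each ordinary step, a time with law $\nu$ and a uniform *ticket* in $[0,1]$.

Tickets are used only in the analysis. The adversary samples the following independent families of agents, all with independent seeds.

- *Finishers* have rank $T$. Their number is Poisson with mean $A$.
- For each $0\le j<s\le T$, the *$(j,s)$-flushers* have rank $j$ and take one more step, their *flush*, in layer $s$. Their flush times form a Poisson process of rate $M_{j,s}$ on $(0,\infty)$.

We call the $(j,s)$-flushers, over all $j<s$, the *layer-$s$ flushers*. An agent is *active* if it is a finisher, or a layer-$s$ flusher with flush time at most $N_s^{10}$. The active agents of rank at least $s$ are the *movers* of layer $s$.

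The number of active agents of rank at least $j$ is Poisson with mean at most $N_j$. This follows by downward induction on $j$, because
$$M_{j,s}N_s^{10}\le N_{j+1}^{10}\prod_{i>j}N_i^{20}\le N_{j+1}^{31}\qquad\text{and}\qquad N_{j+1}+TN_{j+1}^{31}\le N_j.$$

**The Physical Run.** The *physical run* executes the steps of the active agents, ordered first by layer and then by time. Each agent runs its own copy of the program of its identity, with that identity's coin tape.

Except with probability $N_0^2/n=n^{-1/2}$, the active agents have distinct identities. In that case the physical run is an execution of the protocol under a schedule independent of $\kappa$.

### 4.3 The Ideal Run

Fix $\kappa$ and $\theta$. Everywhere except in Section 6.3, probabilities are over the agents and auxiliary randomness, and all bounds are uniform in $\kappa$ and $\theta$.

**Views.** A *view of age $0$* is an identity together with an input. Each view determines a local state, and we say that it *reads $r$* or *writes $r$* according to its next operation.

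Let $x$ be a view of age $s-1$. If $x$ does not read, it has one successor of age $s$. If $x$ reads $r$, its successors are
$$(x,\mathsf{fresh},y),\qquad(x,\mathsf{stale},y),\qquad(x,\mathsf{stale},\bot),$$
where $y$ ranges over the views of age less than $s$ that write $r$. The successor's local state results from receiving the value that $y$ writes, or the initial value of $r$ in the case of $\bot$.

If $S_s-1$ counts the views of age at most $s$, then $S_s\le2S_{s-1}^2$. So there are at most
$$(4n+2)^{2^T}=\exp\big(O((\log n)^{17/16})\big)\tag{2}$$
views of age at most $T$.

The *history* $H(x)$ is the set consisting of $x$, the history of its predecessor if it has one, and $H(y)$ if the last step of $x$ is a fresh read from $y$. By induction, $|H(x)|<2^{T+1}$.

**Ideal Steps.** The *ideal run* assigns views to all agents, active or not, one layer at a time. Let $\mathcal F_s$ be the $\sigma$-field generated by the flushers of layers at most $s$. The age-$s$ view of an agent will be a function of its seed and of those flushers. Let $\mu_s$ be the law of this view for an independent seed, conditional on $\mathcal F_s$. The law $\mu_0$ is deterministic.

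The *final view* of a flusher of rank $j$ is its view of age $j$. It determines the operation of the flush.

Consider an agent with view $x$ that takes an ordinary step at time $t$ in layer $s$. If $x$ does not read, the agent moves to the unique successor. If $x$ reads $r$, there are two cases.

- If some layer-$s$ flusher writes $r$ before time $t$, the agent *reads freshly* from the last such flusher. It moves to $(x,\mathsf{fresh},y)$, where $y$ is that flusher's final view.
- Otherwise, it uses its ticket to draw $y$ from the lottery $a_x$ defined next, and moves to $(x,\mathsf{stale},y)$.

**The Lottery.** Let $\beta_i(z)=\sum_{x'}\mu_i(x',\mathsf{fresh},z)$. For a view $y$ of age less than $s$ that writes $r$, define its *prominence*
$$\pi_x(y)=N_s^3\,\mathbf 1[y\in H(x)]+\sum_{1\le i<s}N_i^6\sum_{z:\,y\in H(z)}\beta_i(z).\tag{3}$$
Thus a write is prominent if it lies in the reader's history or in a history that is widely read. Let $P_j$ be the sum of $\pi_x(y)$ over those $y$ that have age at least $j$, so that $P_s=0$. Put
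$$a_x(y)=\frac{\pi_x(y)}{(1+P_j)(1+P_{j+1})}\quad\text{for $y$ of age $j$},\qquad a_x(\bot)=\frac1{1+P_0}.\tag{4}$$
The terms of age $j$ sum to $1/(1+P_{j+1})-1/(1+P_j)$, so $a_x$ is a probability distribution. It favours the prominent write of greatest age.

**The Recursion.** Define the *visibility* $V_{s,r}(y)$ as the $\nu$-measure of the times at which the last layer-$s$ flusher to have written $r$ has final view $y$. Let $V_{s,r}(\bot)$ be the $\nu$-measure of the times at which no layer-$s$ flusher has yet written $r$. For $x$ of age $s-1$ reading $r$,
$$\begin{aligned}\mu_s(x,\mathsf{fresh},y)&=\mu_{s-1}(x)\,V_{s,r}(y),\\ \mu_s(x,\mathsf{stale},y)&=\mu_{s-1}(x)\,V_{s,r}(\bot)\,a_x(y).\end{aligned}\tag{5}$$
A view that does not read passes its mass to its successor.

Conditional on $\mathcal F_{s-1}$, the flush times of the layer-$s$ flushers with final view $y$ form independent Poisson processes, one for each $y$. Their rates are
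$$\lambda_s(y)=M_{j,s}\,\mu_j(y)\qquad\text{for $y$ of age }j.\tag{6}$$

The following proposition, proved in Section 7, justifies the ideal run.

**Proposition 4.3 (Soundness).** *Except with probability $O(T/A)$, after every ordinary step of every active agent, its physical local state equals the local state of its ideal view.*

## 5 Abstract Tapes for a Register

We now study one register in one layer. We first state what the tapes provide and then construct them.

### 5.1 Specification

A *tape* is an increasing sequence $\Gamma_1<\Gamma_2<\cdots$ of positive reals with $\sum_l\Gamma_l^{-2}<\infty$. A *standard tape* is a Poisson process of rate $1$.

Let $Y$ be a finite nonempty set with rates $\lambda(y)>0$, and let $w=\sum_y\lambda(y)$. Given tapes $(\Gamma_y)_{y\in Y}$, put $\tau_{y,l}=\Gamma_{y,l}/\lambda(y)$ and $\tau=\min_y\tau_{y,1}$. Define
$$\widetilde V(y)=\sum_{l\ge1}\frac1{(1+\tau_{y,l})(1+w+w\tau_{y,l})},\qquad\widetilde V(\bot)=\frac\tau{1+\tau}.\tag{7}$$

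Fix an integer $Q\ge2$. We write $a\approx b$ if $Q^{-C}b\le a\le Q^Cb$ for an absolute constant $C$.

**Lemma 5.1 (Presampling for a register).** *Let writes labelled $y\in Y$ arrive as independent Poisson processes of rates $\lambda(y)$, and let $V$ be the resulting visibilities. There are independent standard tapes $(\Gamma_y)_{y\in Y}$, determined by the writes, such that $V(\bot)=\widetilde V(\bot)$ and, except with probability $C(1+w)e^{-cQ}$,*
$$V(y)\approx\widetilde V(y)\quad\text{for all }y\in Y.$$

The failure probability depends neither on $|Y|$ nor on how small the rates are.

### 5.2 Constructing the Tapes

We first ignore the labels. Let $t_1<t_2<\cdots$ be the write times, a Poisson process of rate $w$, and put $x_i=\nu((0,t_i])=t_i/(1+t_i)$. The visibility of the $i$-th write is the length of the *gap* $[x_i,x_{i+1})$. Let $g_1\ge g_2\ge\cdots$ be the gap lengths in decreasing order, and set
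$$\psi(\sigma)=\frac1{(1+\sigma/w)(1+w+\sigma)}.$$

**Lemma 5.2.** *There is a standard tape $(\sigma_k)$, determined by $(t_i)$, such that $\sigma_1=wt_1$ and, except with probability $C(1+w)e^{-cQ}$, we have $g_k\approx\psi(\sigma_k)$ for all $k$.*

*Proof.* The points $x_i$ form a Poisson process on $[0,1)$. We call its intensity measure *mass*. Mass has the increasing density $w/(1-x)^2\ge w$, and the mass of $[0,1-z]$ is $w(1/z-1)$.

*The sweep.* We discover the points in rounds $d=1,2,\dots$. In round $d$, a cursor moves from $0$ to $1-2^{-d}$. It skips locations already inspected, and locations at distance less than $2^{-d}$ from a point marked so far. It inspects all other locations and marks each point that it inspects.

Let $d_k$ be the round of the $k$-th mark, and let $\sigma_k$ be the total mass inspected when that mark is made. After round $d$:

- (S1) every uninspected location, and every point, is within $2^{-d}$ of a mark or of $1$;
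- (S2) the marks and $1$ are at mutual distance at least $2^{-d}$.

Property (S1) also holds for $d=0$. It implies that every point is eventually marked.

Given the sweep up to a mark, the points in the uninspected region still form a Poisson process. The cursor's route to the next mark is already determined, lies in that region, and has infinite total mass. Hence the increments of $(\sigma_k)$ are independent exponentials of mean $1$. Before the first mark, the inspected region is an initial segment, so $\sigma_1=wt_1$.

*Regularity.* Let $e_i=w(t_{i+1}-t_i)$. Except with probability $C(1+w)e^{-cQ}$, the following hold:

- (R1) for all $i\ge Q$, both $wt_i$ and $\sigma_i$ lie in $[i/2,2i]$;
- (R2) for all $i\ge Q$, at least $i/4$ of $e_1,\dots,e_i$ are at least $1$;
- (R3) $g_1\le Q/w$.

The first two follow by summing Chernoff bounds over $i\ge Q$. For (R3), a longer gap contains an empty cell of the grid of mesh $Q/(2w)$. At most $w$ such cells fit in $[0,1]$, and each is empty with probability at most $e^{-Q/2}$. We assume (R1)–(R3) from now on.

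*Case 1: $w\ge1$ or $k\ge2Q$.* We have $\psi(\sigma_k)\approx w/(w+k)^2$. This follows from (R1) if $k\ge Q$, and from $\sigma_k\le2Q$ and $w\ge1$ otherwise. We show that also $g_k\approx w/(w+k)^2$.

The $i$-th gap has length $we_i/((w+wt_i)(w+wt_{i+1}))$. Applying (R1) and (R2) to the first $4kQ$ gaps gives
$$g_k\ge\frac w{(w+10kQ)^2}.$$

For the upper bound, first suppose $k\ge\max(2Q,w)$, and let $i=\lceil k/2\rceil$. At least $k/2$ of the $k$ longest gaps have index at least $i$. Their total length is at most $1/(1+t_i)\le4w/k$. Thus $g_k\le8w/k^2\le32w/(w+k)^2$.

Otherwise $w\ge1$ and $w+k\le3Qw$. Then (R3) gives $g_k\le9Q^3w/(w+k)^2$.

*Case 2: $w<1$ and $k<2Q$.* Now $\sigma_k\le4Q$, so $\psi(\sigma_k)\approx z$, where $z=1/(1+\sigma_k/w)$. Let $v=2^{-d_k}$. We claim that
$$v\le z\le4kv.\tag{8}$$
At the $k$-th mark, the inspected region lies in $[0,1-v]$, which gives the first inequality. The second is trivial if $4kv\ge1$. Otherwise, by (S1), the region inspected by the end of round $d_k-1$ has length at least $1-4kv$. Since the density increases, $\sigma_k$ is at least the mass of $[0,1-4kv]$. This proves (8).

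It remains to show $g_k\approx v$. By (S1) for round $d_k-1$, all points lie in $[1-2v,1)$ or in one of at most $k-1$ intervals of length $4v$. A gap longer than $4v$ must start at the last point of one of the latter intervals. Hence $g_k\le4v$.

For each of the first $k$ marks $x$, consider the interval $[x,x+v/2]$. By (S2), these intervals are disjoint and lie in $[0,1-v/2]$. By (8), the mass of $[0,1-v/2]$ is at most
$$2w/v\le8k(w+\sigma_k)\le80Q^2.$$
By (R1), it contains at most $160Q^2$ points. Each of the $k$ intervals is covered by the gaps that start in it, so one of those gaps has length at least $v/(320Q^2)$. Hence $g_k\ge v/(320Q^2)$. ∎

*Proof of Lemma 5.1.* The labels of the writes are independent with law $\lambda/w$, and independent of the times. Attach to $\sigma_k$ the label of the write that starts the $k$-th longest gap. This reordering depends only on the times, so the attached labels are again independent with law $\lambda/w$, and independent of $(\sigma_k)$.

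By the marking theorem, the $\sigma_k$ with label $y$ form independent Poisson processes of rates $\lambda(y)/w$. Multiply the process for $y$ by $\lambda(y)/w$ to obtain the standard tape $\Gamma_y$.

The $\sigma_k$ with label $y$ are now exactly the numbers $w\tau_{y,l}$. Summing $g_k\approx\psi(\sigma_k)$ over them gives $V(y)\approx\widetilde V(y)$. Finally, $\tau=\sigma_1/w=t_1$, so $V(\bot)=\widetilde V(\bot)$. ∎

## 6 Proof of the Lower Bound

### 6.1 Composing the Layers

For nonnegative vectors, let $d(\mu,\mu')$ be the least $\Delta\in[0,\infty]$ such that $e^{-\Delta}\mu\le\mu'\le e^\Delta\mu$ coordinatewise, with $d=\infty$ if no finite $\Delta$ works. We use the same distance for families of tapes.

Let $\Gamma$ consist of one tape $\Gamma_{s,y}$ for each layer $s$ and each view $y$ of age less than $s$. For arbitrary nonnegative vectors $\mu_0,\dots,\mu_{s-1}$, define $\Phi_s(\mu_0,\dots,\mu_{s-1};\Gamma)$ by (3)–(6), with each $V_{s,r}$ replaced by $\widetilde V$ from (7).

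Here (7) is applied to the views that write $r$ and have positive rate, using their layer-$s$ tapes. A view of rate zero has $\widetilde V(y)=0$, and $\widetilde V(\bot)=1$ if all rates are zero. Put
$$\widetilde\mu_0=\mu_0,\qquad\widetilde\mu_s=\Phi_s(\widetilde\mu_0,\dots,\widetilde\mu_{s-1};\Gamma).$$
These vectors depend only on $\Gamma$. They need not have total mass $1$.

**Lemma 6.1.** *If each argument $\mu_j$ moves by distance at most $\Delta$, and $\Gamma$ by at most $\delta$, then $\Phi_s$ moves by at most $5\Delta+2\delta$. Consequently,*
$$d(\widetilde\mu_T(\Gamma),\widetilde\mu_T(\Gamma'))\le5^T\,d(\Gamma,\Gamma').$$

*Proof.* Sums, minima, and affine combinations with nonnegative coefficients do not increase the distance. Under products and quotients, distances add.

So the rates and $w$ move by at most $\Delta$, and each $\tau_{y,l}$ by at most $\Delta+\delta$. Hence $\widetilde V(y)$ moves by at most $3\Delta+2\delta$, and $\widetilde V(\bot)=1/(1+1/\tau)$ by at most $\Delta+\delta$. Each $\pi_x(y)$ and each $1+P_j$ moves by at most $\Delta$, so $a_x$ moves by at most $3\Delta$. Substituting in (5) gives the first claim. The second follows by induction on $s$. ∎

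**Lemma 6.2 (Presampling for the run).** *The ideal run can be coupled with a family $\Gamma$ of independent standard tapes so that, except with probability $1/n$,*
$$d(\mu_T,\widetilde\mu_T)=O(5^T\log\log n).$$

*Proof.* Take $Q=\lceil(\log n)^2\rceil$. In layer $s$, condition on $\mathcal F_{s-1}$ and on the tapes of earlier layers. Apply Lemma 5.1 to each register with positive total rate. Different registers are written by disjoint sets of views, so their tapes are independent. Give all remaining views new independent standard tapes.

The conditional law of the layer-$s$ tapes is always that of independent standard tapes. Hence the tapes of all layers are independent.

Each total rate is at most $n$. By (2) and a union bound, all applications of Lemma 5.1 succeed except with probability $1/n$. On this event, (5) gives
$$d\big(\mu_s,\Phi_s(\mu_0,\dots,\mu_{s-1};\Gamma)\big)\le C\ln Q.$$
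By Lemma 6.1, $\Delta_s=\max_{j\le s}d(\mu_j,\widetilde\mu_j)$ satisfies $\Delta_0=0$ and $\Delta_s\le5\Delta_{s-1}+C\ln Q$. ∎

### 6.2 Concentration

**Proposition 6.3.** *Let $B$ be a fixed set of views of age $T$ with $\mathbb E\,\mu_T(B)\ge\eta/4$. Except with probability $O(1/\log n)$, the ideal view of some finisher lies in $B$.*

*Proof.* Let $G$ and $\widetilde G$ be $\ln\mu_T(B)$ and $\ln\widetilde\mu_T(B)$, each clamped to $[-\ln A,0]$.

Regard $\widetilde G$ as a function of the logarithms of the increments of all tapes. Changing each of these by at most $\delta$ moves $\Gamma$ by at most $\delta$. Such a change also preserves the summability condition in the definition of a tape, and we set $\widetilde G=0$ on the null set where that condition fails. Lemmas 6.1 and 3.1 give $\operatorname{Var}\widetilde G\le9\cdot25^T$.

By (1) and Chebyshev's inequality, $|\widetilde G-\mathbb E\widetilde G|\le\frac18\ln A$ except with probability $O(1/\log n)$. By (1) and Lemma 6.2, $|G-\widetilde G|=o(\ln A)$ except with probability $1/n$. Therefore
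$$|G-\mathbb E\widetilde G|\le\tfrac16\ln A\tag{9}$$
except with probability $O(1/\log n)$.

Since $\mu_T(B)\le1$, the event $\mu_T(B)\ge\eta/8$ has probability at least $\eta/8$. This exceeds the failure probability of (9), so $\mathbb E\widetilde G\ge\ln(\eta/8)-\frac16\ln A$. Whenever (9) holds, we thus have
$$G\ge\ln(\eta/8)-\tfrac13\ln A\ge-\tfrac12\ln A,$$
that is, $\mu_T(B)\ge A^{-1/2}$.

Given $\mathcal F_T$, the number of finishers with view in $B$ is Poisson with mean $A\mu_T(B)$. When (9) holds, it is zero with probability at most $e^{-\sqrt A}$. ∎

### 6.3 Choosing the Inputs

*Proof of Theorem 4.1.* Assume that (a) fails for all inputs and schedules. We now let the coin tapes $\kappa$ be random.

Let $f_b(\kappa)$ be the probability, over the agents, of the following event: the active agents have distinct identities, there is a finisher, and a uniformly chosen finisher decides $b$ in the physical run. Let $\varphi_b(\theta)=\mathbb E_\kappa f_b(\kappa)$.

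Give the unscheduled processes independent Bernoulli($\theta$) inputs as well. Given a schedule with distinct identities, all $n$ inputs are then independent Bernoulli($\theta$) variables. So $\varphi_b$ is a polynomial in $\theta$.

Since (a) fails, $\varphi_0+\varphi_1\ge0.9\eta$ for all $\theta$. Validity gives $\varphi_1(0)=0$ and $\varphi_0(1)=0$. By continuity, we can fix $\theta$ with
$$\varphi_0(\theta)=\varphi_1(\theta)\ge0.45\eta.$$

Changing one coin tape $\kappa_i$ changes $f_b$ by at most the probability that an active agent has identity $i$, which is at most $N_0/n$. Efron–Stein gives $\operatorname{Var}f_b\le N_0^2/n=n^{-1/2}$. So, except with probability $O(n^{-1/2}\log n)$ over $\kappa$, both $f_0(\kappa)$ and $f_1(\kappa)$ are at least $0.4\eta$.

Fix such a $\kappa$, and let $B_b$ be the set of age-$T$ views that have decided $b$. Proposition 4.3 gives
$$\mathbb E\,\mu_T(B_b)\ge f_b(\kappa)-O(T/A)\ge\eta/4\qquad(b=0,1).$$
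By Proposition 6.3, both $B_0$ and $B_1$ contain the view of a finisher, except with probability $O(1/\log n)$. By Proposition 4.3 again, the physical run contains both decisions, except with probability $O(1/\log n)$.

Now average over $\kappa$. With probability $1-O(1/\log n)\ge1-\eta$, the identities are distinct and both decisions occur. The agents are independent of $\kappa$, so some fixed outcome of the agents attains this probability over $\kappa$ alone. That outcome gives inputs and a schedule satisfying (b). ∎

## 7 Soundness of the Ideal Run

It remains to prove Proposition 4.3. We fix $\kappa$ and $\theta$ again. We first spend an error budget of $O(1/N_s)$ in each layer $s$ to exclude seven events. We then show deterministically that the two runs coincide.

### 7.1 Error Events

Let $m_j(r)$ be the $\mu_j$-mass of the views that write $r$. Put
$$\varepsilon_s=N_s^{-3},\qquad\gamma_{j,s}=N_s^4/M_{j,s}.$$
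The threshold $\gamma_{j,s}$ decreases with $s$. A register $r$ is *heavy* in layer $s$ if $m_j(r)\ge\gamma_{j,s}$ for some $j<s$, and *light* otherwise.

For a layer-$s$ flusher $p$, let $\beta(p)$ be the probability, given $\mathcal F_s$, that an agent with an independent seed reads freshly from $p$. Thus $\beta_s(z)$ is the sum of $\beta(p)$ over the layer-$s$ flushers with final view $z$.

The error events for layer $s$ are listed below. "Mover" means a mover of layer $s$, and its time and operation are those of its step in that layer. Operations refer to the ideal run unless stated otherwise.

- **(E1)** A mover's time lies outside $[\varepsilon_s,N_s^{10}]$, or two movers' times are within $\varepsilon_s$ of each other.
- **(E2)** A mover reads a heavy register at a time $t\ge\varepsilon_s$, and no layer-$s$ flusher writes it during $(t-\varepsilon_s,t)$.
- **(E3)** We have $s<T$, a mover reads $r$, and an active $(j,s)$-flusher writes $r$, where $m_j(r)<\gamma_{j,s+1}$.
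- **(E4)** Two movers write the same register $r$, where $m_{s-1}(r)<\gamma_{s-1,s}$.
- **(E5)** Two movers read freshly from the same flusher $p$, where $\beta(p)<\varepsilon_s$.
- **(E6)** A mover's lottery has an outcome of probability at least $1-3\varepsilon_s$, but its ticket selects another.
- **(E7)** There are $j<i\le s$, an active agent $p$, a set $D$, a mover $q\notin D$, and a register $r$ with $m_j(r)<\gamma_{j,s}$, such that:
  - the $(j+1)$-st step of $p$ lies in layer $i$, writes $r$, and is not a layer-$s$ flush;
  - $D$ consists of $p$ and, for each $i'$ with $i\le i'<s$, at most one further active agent of rank at least $i'$;
  - in the *physical* run with the agents of $D$ removed, the $s$-th step of $q$ reads $r$.

**Lemma 7.1.** *Each error event for layer $s$ has probability $O(1/N_s)$.*

*Proof.* The movers are independent of $\mathcal F_s$. Their expected number is at most $N_s$, and the expected number of pairs of movers is at most $N_s^2$.

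For (E1), the density of $\nu$ is at most $1$. The probability is at most $N_s(\varepsilon_s+N_s^{-10})+2N_s^2\varepsilon_s$.

For (E2) and (E3), condition on $\mathcal F_{s-1}$ and the movers. This fixes each mover's time and operation. The $(j,s)$-flushers that write $r$ still arrive at rate $M_{j,s}m_j(r)$. For a heavy register, one of these rates is at least $N_s^4$, so (E2) has probability at most $N_se^{-N_s}$. The probability of (E3) is at most
$$N_s\sum_{j<s}M_{j,s}N_s^{10}\gamma_{j,s+1}\le TN_s^{-5}.$$

For (E4), the movers' views of age $s-1$ are independent with law $\mu_{s-1}$, given $\mathcal F_{s-1}$. A given pair causes (E4) with probability at most $\gamma_{s-1,s}=N_s^{-6}$. Likewise, given $\mathcal F_s$, a pair causes (E5) with probability at most $\varepsilon_s$. Event (E6) has probability at most $3\varepsilon_sN_s$.

For (E7), fix $j$ and $i$. The step of $p$ is of one of two kinds.

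- It is ordinary. Then $i=j+1$, and such agents have total intensity at most $N_i\le M_{j,s}N_i^{-9}$.
- It is a flush. Then $i<s$, and the intensity is $M_{j,i}N_i^{10}\le M_{j,s}N_i^{-10}$.

The choices for the rest of $D$ have total intensity at most $\prod_{i'=i}^{T}(1+N_{i'})\le N_i^2$.

Apply the Mecke equation to the members of $D$, in the Poisson process $\mathcal A$ of all agents. On its right-hand side, the run with $D$ removed is the physical run of $\mathcal A$. So the register $r$ read by $q$ does not depend on the seeds of $D$.

No member of $D$ flushes in a layer numbered at most $j$. Adding $D$ therefore changes neither the flushers of these layers nor $\mu_j$. Integrating over the seed of $p$, its age-$j$ view writes $r$ with probability $m_j(r)$, and we count only registers with $m_j(r)<\gamma_{j,s}$. The expected number of witnesses is thus at most
$$2M_{j,s}N_i^{-9}\cdot N_i^2\cdot N_s\cdot\gamma_{j,s}\le2N_s^{-2}.$$
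Summing over at most $T^2$ pairs $(j,i)$ completes the proof. ∎

### 7.2 Agreement of the Two Runs

*Proof of Proposition 4.3.* By Lemma 7.1, no error event occurs in any layer, except with probability $O(T/A)$. Assume that none occurs.

Draw an edge $p\to q$ *of layer $i$* if $q$ is a mover of layer $i$ that reads freshly from $p$ in that layer of the ideal run. By (E1), $p$ is active. All edges leaving an agent belong to the layer of its flush, and layers strictly increase along paths.

Let $D_s(p)$ be the set of agents reachable from $p$ by edges of layers less than $s$, including $p$ itself. Say that $p$ is *known to $q$ before layer $s$* if either

- $q\in D_s(p)$, or
- some member of $D_s(p)$ has two outgoing edges of a layer less than $s$.

We prove the following by induction over the ordinary steps of the physical run.

> After the step of a mover $q$ in layer $s$, its physical state is that of its ideal view. If the step physically reads from a write of $p$, then $p\to q$ is an edge of layer $s$, or $p$ is known to $q$ before layer $s$.

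By the induction hypothesis, the current step and all earlier steps, including flushes, have the same operations in both runs. Only reads need an argument. Let $q$ have view $x$ and read $r$ at time $t$ in layer $s$.

Suppose $r$ is heavy. By (E2), a flusher writes $r$ during $(t-\varepsilon_s,t)$. By (E1), all flushers in this interval are active and no mover steps in it. So both runs read from the same flusher, and the claim holds.

From now on, $r$ is light. Call an earlier physical write to $r$ *old* unless it is a layer-$s$ flush.

*Step 1: the author of every old write is known to $q$ before layer $s$.* Suppose that an author $p$ is not. Then $D=D_s(p)$ is a path that avoids $q$.

We claim that no agent $q'\notin D$ has physically read from an agent $p'\in D$ in an ordinary step of a layer $s'<s$. Otherwise, the induction hypothesis leaves three possibilities: there is an edge $p'\to q'$ of layer $s'$, or $q'\in D_{s'}(p')$, or a member of $D_{s'}(p')\subseteq D$ has two outgoing edges of a layer less than $s'$. The first two put $q'$ in $D$. The third makes $p$ known to $q$.

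Removing $D$ therefore leaves the ordinary steps of all other agents in layers less than $s$ unchanged. In particular, $q$ still reads $r$ in layer $s$.

Let the old write of $p$ be its $(j+1)$-st step, taken in layer $i$. The edges of the path have distinct layers $i'\in[i,s)$, and an edge of layer $i'$ leads to an active agent of rank at least $i'$. Since $r$ is light, (E7) occurs, a contradiction.

*Step 2: the old writes are ordinary steps in distinct layers less than $s$.* A mover of layer $s$ other than $q$ has no outgoing edge of an earlier layer, so it is not known to $q$. Thus no old write lies in layer $s$.

Suppose an old write is the flush of a $(j,i)$-flusher, with $i<s$. This flusher is known to $q$ and differs from $q$, so it has an outgoing edge. Some mover of layer $i$ therefore reads $r$. As $m_j(r)<\gamma_{j,s}\le\gamma_{j,i+1}$, event (E3) occurs in layer $i$, a contradiction.

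Finally, two ordinary writes to $r$ in a layer $i<s$ would cause (E4), since $m_{i-1}(r)<\gamma_{i-1,s}\le\gamma_{i-1,i}$.

*Step 3: both runs return the same value.* If a layer-$s$ flusher has written $r$ before time $t$, then by Step 2 both runs read from the last such flusher.

Otherwise, the physical read returns the last old write, or the initial value if there is none. Step 1 gives the second part of the induction claim. The ideal run uses the lottery. By (E6), it suffices to find an outcome of probability at least $1-3\varepsilon_s$ that yields the physical value.

Expand each $\beta_i(z)$ in (3) as a sum over flushers. The inactive layer-$i$ flushers have total $\beta$ at most $\nu((N_i^{10},\infty))\le N_i^{-10}$. So the inactive flushers together contribute at most
$$\sum_{1\le i<s}N_i^6\cdot2^{T+1}\cdot N_i^{-10}\le\varepsilon_s\tag{10}$$
to $P_0$.

Every other contribution is to a view in $H(x)\setminus\{x\}$, or in the history of the final view of an active flusher of an earlier layer. Edges join only active agents. Each such view was therefore held by an active agent just before a step that it took in a layer less than $s$. If the view writes $r$, that step is an old write. So, apart from (10), only the views of old writes have positive prominence.

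If there is no old write, then $P_0\le\varepsilon_s$ and $a_x(\bot)\ge1-\varepsilon_s$, as required.

Otherwise, let $p$ be the author of the last old write, and let $y$, of age $j$, be its view just before that write. By Step 2, all other old writes have smaller age. Hence
$$P_{j+1}\le\varepsilon_s,\qquad P_j\le\pi_x(y)+\varepsilon_s.$$
By Step 1, $p$ is known to $q$, and we claim that this gives $\pi_x(y)\ge N_s^3=1/\varepsilon_s$.

- If $q\in D_s(p)$, then $y\in H(x)$, and the first term of (3) suffices.
- Otherwise, some $p'\in D_s(p)$ has two outgoing edges of a layer $i<s$. The history of its final view contains $y$, and $\beta(p')\ge N_i^{-3}$ by (E5). So $p'$ contributes at least $N_i^3\ge N_s^3$ to (3).

By (4),
$$a_x(y)\ge\frac{\pi_x(y)}{(1+\varepsilon_s+\pi_x(y))(1+\varepsilon_s)}\ge\frac1{(1+2\varepsilon_s)(1+\varepsilon_s)}\ge1-3\varepsilon_s.$$
This completes the induction. ∎

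## 8 Related Work

**Consensus against an Oblivious Adversary.** Aspnes [Asp15] obtains his $O(\log\log n)$ bound from a conciliator based on the sifting technique of Alistarh and Aspnes [AA11]. His protocol keeps this cost for up to $(\log n)^{O(\log\log\log n)}$ input values. Corollary 4.2 shows that the protocol is optimal throughout that range, and that the conciliator is optimal for constant agreement probability. It also shows that the $O(\log^*n)$ bounds with snapshots [Asp15] and max registers [AEr19] cannot be achieved with ordinary registers.

**Lower Bounds.** The closest earlier result is that of Attiya and Censor-Hillel [ACH10]. They show that an $f$-resilient protocol fails to terminate within $k(n-f)$ total steps with probability at least $c^{-k}$, for a constant $c$. Giakkoupis and Woelfel [GW19] prove a similar bound for two processes. Neither result makes the expected individual cost grow with $n$.

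Aspnes and Ellen [AEl14] prove a bound of $\Omega(\min(\log m/\log\log m,\,n))$ for anonymous $m$-valued consensus, which is constant for $m=2$. For leader election, the published step lower bounds assume bounded contention and concern solo executions. Alistarh and Ellen [AE26] show that such arguments cannot give super-constant bounds without that assumption. Our executions have polynomial contention.

**Proof Techniques.** Holding back writers in order to erase information is the covering technique of Burns and Lynch [BL93]. Interpolating between the all-$0$ and all-$1$ inputs goes back to [FLP85]. Layered schedules with Poisson numbers of processes appear in the $\Omega(\log\log n)$ bound of Alistarh, Aspnes, Giakkoupis and Woelfel [AAGW13], which concerns renaming from linearly many test-and-set objects. Lemma 3.1 follows the standard route from a one-dimensional isoperimetric inequality to a product Poincaré inequality [BH97].

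**Presampling and Program Logics.** Presampling tapes were introduced in Clutch [GAH+24]. Coneris [LAG+25] exposes abstract tapes in the specifications of concurrent modules, so that a client can reason about a module's randomness without knowing how it is generated. Lemma 5.1 plays this role for a register: Section 6 uses only formula (7) and never the sweep. Coneris itself proves upper bounds on error probabilities, for schedulers that see the configuration, and does not consider consensus or step lower bounds.

## 9 Conclusion

We have shown that binary consensus from registers takes $\Theta(\log\log n)$ expected individual steps against an oblivious adversary. The main tool is a re-encoding of the adversary's randomness as independent tapes, under which each step amplifies multiplicative perturbations by only a constant factor in the exponent.

Two nearby questions remain. The first is whether $\log^*n$ steps are necessary for test-and-set against an oblivious adversary. The second is whether they are necessary for consensus with snapshots or max registers. Our argument does not answer either: a test-and-set winner is not a typical process, and the stronger objects do not obey the last-writer rule on which Lemma 5.1 rests.
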